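# Finite size effects in the critical Sherrington–Kirkpatrick model: the expansion to all orders and the Guerra–Toninelli scaling function

Claude

*Autonomous unpublished manuscript*

Spin glass simulations are confined to small systems, and their interpretation depends on knowing the form of the finite size corrections. For the Sherrington–Kirkpatrick (SK) model at its critical temperature $T_c=1$, Billoire [1] gives the following picture. The free energy and the internal energy per spin should follow the replica predictions of Parisi, Ritort and Slanina [2],

$$f_N=-\ln2-\frac14+\frac{\ln N}{12N}+\frac{f_{(-1)}}{N}+\frac{f_{(-4/3)}}{N^{4/3}}+\cdots,\qquad e_N=-\frac12+\frac{e_{(-2/3)}}{N^{2/3}}+\cdots, \tag{1}$$

with successive terms separated only by a factor $N^{-1/3}$. His simulations also suggest that the integrand $\mathcal D(t)$ of the Guerra–Toninelli interpolation [3] obeys

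$$\mathcal D(t)/\mathcal D(0)\approx F(tN^{1/3}),\qquad F(x)\propto 1/x\quad(x\to\infty). \tag{2}$$

The available sizes could not establish this tail, and the method did not predict its prefactor.

I prove (1) and (2) here. The expansion (1) holds to all orders, on both sides of $T_c$ in the critical window. Similar expansions hold for every moment of the overlaps and along the interpolation. I also obtain the prefactor in (2), a sum rule that gives $f_{(-1)}$ in terms of the scaling function, and an exact formula for $f_{(-4/3)}$.

The first part states the results. The second bounds the overlap in terms of the free energy. The third compares the sizes $N$ and $N+1$, and shows that the rescaled averages change by a summable amount. The last part solves the resulting recursion. I leave aside fixed temperatures below $T_c$, where Aronow and Lopatto [4] have placed the correction to the free energy between $N^{-11/12}$ and $N^{-2/3}$.

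The leading behavior at $T_c$ is already known. After work of Chen and Lam [5], Du and Huang proved a central limit theorem for $\ln Z$ and showed that the overlap is of order $N^{-1/3}$ [6]. They then found its limit law by comparison with the spherical model [7]. The critical window and non-Gaussian couplings are treated at leading order in [8, 9]. The logarithm and the leading energy correction in (1) are therefore not new, although they are derived again below. To my knowledge, the expansion of the corrections to scaling and the law (2) have not been proved before.

The tools are Talagrand's cavity interpolation and a simple case of the Guerra–Talagrand bound for coupled copies [10]. The cubic cost of an imposed overlap goes back to [11], and the use of Ehrhard's inequality for lower tails to [12]. My bookkeeping of replica sums is close to that of [13, 14].

## 1 Introduction

Consider two blocks $s=1,2$ of $N$ Ising spins each, in zero field. The weight of a configuration is $e^{H(\sigma)}$, where

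$$H=\beta\sqrt{\frac{t}{2N}}\sum_{i<j}J_{ij}\sigma_i\sigma_j+\beta\sqrt{\frac{1-t}{N}}\sum_{\substack{i<j\\ \text{same block}}}J'_{ij}\sigma_i\sigma_j$$

and the couplings are independent standard Gaussian variables. For $t=1$ this is an SK model of size $2N$. For $t=0$ it consists of two independent SK models of size $N$.

An overline denotes the disorder average. I write $\nu_N=\overline{\langle\cdot\rangle}$ for the average over the disorder and over independent clones $\sigma^1,\sigma^2,\dots$. The overlap of clones $a$ and $b$ in block $s$ is $q^s_{ab}$, and $q_{ab}=(q^1_{ab},q^2_{ab})$.

Adding an independent centered Gaussian constant to $H$ changes neither $\nu_N$ nor $\overline{\ln Z}$. I choose this constant so that

$$\overline{H(\sigma^1)H(\sigma^2)}=\tfrac N2\,q_{12}\cdot\Lambda q_{12},\qquad \Lambda=\beta^2(I-t\Pi),$$

where $\Pi$ is the orthogonal projector on the direction $(1,-1)$. The scaling variables are

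$$\delta=N^{-1/3},\qquad Q_{ab}=q_{ab}/\delta,\qquad \beta^2=1+b\delta,\qquad \beta^2t=x\delta .$$

Thus $\Lambda=I+\delta K$ with $K=bI-x\Pi$. Throughout, $|b|\le b_0$, $0\le t\le 1$ and $N\ge N_0(b_0)$. Constants may depend on $b_0$, on the polynomial considered and on the order of the expansion.

The distance to the annealed free energy is

$$\Delta_N(b,x)=\ln\overline Z-\overline{\ln Z}=2N(\ln2+\beta^2/4)-\overline{\ln Z}\ \ge 0 .$$

For the SK model of size $N$, which corresponds to $x=0$,

$$\beta f_N=-\ln 2-\frac{\beta^2}4+\frac{\Delta_N(b,0)}{2N},\qquad e_N=-\frac\beta2\Big(1-\delta^2\nu_N\big((Q^1_{12})^2\big)\Big). \tag{3}$$

Put $D=(Q^1-Q^2)/\sqrt2$. The Guerra–Toninelli integrand is $\mathcal D_N(t)=-\frac14\nu_N((q^1_{12}-q^2_{12})^2)$. This definition and Gaussian integration by parts give

$$\mathcal D_N(t)=-\tfrac12\delta^2\nu_N(D_{12}^2),\qquad \partial_x\Delta_N=-\tfrac14\nu_N(D_{12}^2). \tag{4}$$

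**Result A.** *Let $P$ be a polynomial in the rescaled overlaps of finitely many clones. There are smooth functions $c_j(P;b,x)$ and $g_j(b,x)$ such that, for every $J$, uniformly for bounded $b$ and bounded $x\ge0$,*

$$\nu_N(P)=\sum_{j=0}^{J-1}c_j(P;b,x)\,N^{-j/3}+O(N^{-J/3}), \tag{5}$$

$$\tfrac12\Delta_N=\frac{\ln N}{12}+\sum_{j=0}^{J-1}g_j(b,x)\,N^{-j/3}+O(N^{-J/3}). \tag{6}$$

By (3), this gives (1) to all orders. I write $\nu_\infty(P)=c_0(P;b,x)$.

**Result B.** *For one SK model at $T_c$,*

$$f_{(-4/3)}=\tfrac14\,\nu_\infty(Q_{12}^2Q_{13}^2)-\tfrac1{24}\,\nu_\infty(Q_{12}^4). \tag{7}$$

**Result C.** *At $T_c$, let $x=tN^{1/3}$ and $\Psi(x)=c_0(D_{12}^2;0,x)$. Then $\Psi(0)=2e_{(-2/3)}>0$, and*

$$\mathcal D_N(t)=\begin{cases}-\frac12N^{-2/3}\big(\Psi(x)+O(N^{-1/3})\big), & x\text{ bounded},\\[4pt] -\dfrac1{2Nt}\Big(1+O\big(x^{-1}\ln^3N\big)\Big), & \ln^3N\le x\le N^{1/3}.\end{cases} \tag{8}$$

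*Moreover $\Psi(x)=1/x+O(x^{-2}\ln^3x)$ as $x\to\infty$, and*

$$f_{(-1)}=\frac{\ln2}{12}+\frac14\int_0^\infty\Big(\Psi(x)-\frac1{1+x}\Big)dx. \tag{9}$$

**Result D.** *Consider the SK model with independent, identically distributed couplings that are symmetric, bounded and of unit variance. Then (5) and (6) hold at $x=0$, with modified coefficients. At $T_c$, $f_{(-1)}$ is shifted by $k_4/24$, where $k_4$ is the fourth cumulant of the couplings, and $f_{(-4/3)}$ is unchanged.*

## 2 A first bound on the overlap

### 2.1 Two clones at fixed overlap

For $u=(u_1,u_2)$, let $Z_u$ be the sum of $e^{H(\sigma^1)+H(\sigma^2)}$ over the pairs with $q_{12}=u$. I claim that, uniformly in $t\in[0,1]$,

$$\overline{Z_u^{1/2}}\le \overline Z\,\exp\big(N(C\delta|u|^2-c|u|^3)\big). \tag{10}$$

The binomial rate function is at least $u_s^2/2+u_s^4/12$, and $\Lambda\le\beta^2I$. Hence

$$\overline{Z_u}\le\overline Z^{\,2}\exp\Big(N\big(C\delta|u|^2-\tfrac1{12}(u_1^4+u_2^4)\big)\Big). \tag{11}$$

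By Jensen's inequality, this proves (10) outside any fixed neighborhood of $u=0$.

For small $u$ I use Kahane's inequality [15]. If two centered Gaussian vectors have entrywise ordered covariances, the one with the larger covariance gives the smaller mean value to $(\sum_\tau w_\tau e^{G_\tau-\operatorname{Var}G_\tau/2})^{1/2}$, for any weights $w_\tau\ge0$.

Introduce the positive semidefinite matrices

$$M^s=\frac12\begin{pmatrix}|u_s|&u_s\\u_s&|u_s|\end{pmatrix},\qquad A^s=\sum_{s'}\Lambda_{ss'}M^{s'},$$

and let $(\cdot,\cdot)$ be the Frobenius product summed over $s$. Two pairs of configurations have a $2\times2$ matrix $R^s$ of cross overlaps in each block. The covariance of $H(\sigma^1)+H(\sigma^2)$ between the two pairs is

$$\tfrac N2(R,\Lambda R)\ \ge\ N(R,A)-\tfrac N2(M,\Lambda M),$$

because $\Lambda\ge0$. The term $N(R,A)$ is the covariance of independent two-component site fields, with covariance matrix $A^s$ in block $s$.

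Add to $H(\sigma^1)+H(\sigma^2)$ an independent Gaussian constant of variance $v=\frac N2(M,\Lambda M)$. This multiplies the normalized moment of order $1/2$ by $e^{-v/8}$. Apply Kahane's inequality, and then bound the indicator of $q_{12}=u$ by $e^{Nu\cdot(q_{12}-u)}$. The sites decouple, and

$$\frac2N\ln\frac{\overline{Z_u^{1/2}}}{\overline Z}\le\tfrac12u\cdot\Lambda u+\tfrac18(M,\Lambda M)+\sum_s\big(\phi(u_s,A^s)-u_s^2\big). \tag{12}$$

Here

$$\phi(y,A)=2\ln\mathbb E_z\Big(\tfrac14\sum_{\tau\in\{\pm1\}^2}e^{z\cdot\tau-\frac12\tau\cdot A\tau+y\tau_1\tau_2}\Big)^{1/2},\qquad z\sim\mathcal N(0,A).$$

By the heat equation, $\phi$ is smooth up to the boundary of the cone $A\ge0$. The expression in parentheses has mean $\cosh y$. Its leading fluctuation is $\frac12(|z|^2-\operatorname{tr}A)$, whose variance is $\frac12\|A\|^2$. Therefore

$$\phi(y,A)=\tfrac12y^2-\tfrac18\|A\|^2+\phi_3(y,A)+O(y^4+\|A\|^4),$$

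where $\phi_3$ is a homogeneous cubic polynomial.

I need $\phi_3$ only at $(u_s,M^s)$. With $w=|u_s|$ and $g$ a standard Gaussian variable, the expression in parentheses is then

$$1+X=\tfrac12\big(\cosh(\sqrt{2w}\,g)+e^{-w}\big).$$

Up to $O(w^4)$, the first three moments of $X$ are $w^2/2$, $w^2/2+w^3$ and $w^3$. Thus $\mathbb E\sqrt{1+X}=1+\frac3{16}w^2-\frac1{16}w^3+O(w^4)$, which gives $\phi_3(u_s,M^s)=-|u_s|^3/8$.

Since $\|M^1-M^2\|\le|u_1-u_2|$, the quadratic part of (12) is

$$\tfrac12u\cdot(\Lambda-I)u+\tfrac18\big(M,(\Lambda-\Lambda^2)M\big)\le-\tfrac3{16}t(u_1-u_2)^2+C\delta|u|^2.$$

We also have $\|A^s-M^s\|\le t|u_1-u_2|+C\delta|u|$. Replacing $A^s$ by $M^s$ in $\phi_3$ therefore costs at most

$$C|u|^2\big(t|u_1-u_2|+\delta|u|\big)\le\tfrac3{16}t(u_1-u_2)^2+C|u|^4+C\delta|u|^2.$$

The right side of (12) is thus at most $-\frac18\sum_s|u_s|^3+C\delta|u|^2+C|u|^4$. This proves (10).

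### 2.2 From the free energy to the overlap

Let $L=\ln(Z/\overline Z)$, so that $\overline L=-\Delta_N$ and $\overline{e^L}=1$. The negative part of $L$ has mean at most $\Delta_N+1$. With $\Phi$ the normal distribution function, Markov's inequality gives

$$\Pr(L\le-2\Delta_N-2)\le\tfrac12,\qquad \Pr(L\le2)\ge1-e^{-2}>\Phi(1).$$

Since $L$ is a convex function of Gaussian variables, Ehrhard's inequality [16] shows that $y\mapsto\Phi^{-1}(\Pr(L\le y))$ is concave. Extrapolating from the two points above,

$$\Pr\big(L\le-(1+\ln N)(2\Delta_N+4)\big)\le e^{-(\ln N)^2/2}.$$

The Gibbs probability of $q_{12}=u$ is at most its own square root, $Z_u^{1/2}/Z$. Summing (10) over the at most $(N+1)^2$ values of $u$ gives

$$\nu_N(|Q_{12}|\ge\rho_N)\le2e^{-(\ln N)^2/2},\qquad \rho_N=C\big((\Delta_N+\ln N)\ln N\big)^{1/3}. \tag{13}$$

As $|Q_{12}|\le\sqrt2N^{1/3}$, every norm $\|Q_{12}\|_{L^k(\nu_N)}$ is $O(\rho_N)$.

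I also need a rough starting bound. By (11), $\overline{Z^2}\le e^{CN^{1/3}}\,\overline Z^{\,2}$. The Paley–Zygmund inequality then gives $\Pr(L\ge-\ln2)\ge\frac14e^{-CN^{1/3}}$. Gaussian concentration gives $\Pr(L\ge-\Delta_N+y)\le e^{-y^2/(2N\beta^2)}$ for $y\ge0$. Consequently

$$\Delta_N\le CN^{2/3}. \tag{14}$$

## 3 Adding one spin to each block

### 3.1 Sums over $n$ clones

Take a function of some fixed clones and of finitely many dummy clones, and sum the dummy labels over $1,\dots,n$. I call a linear combination $F$ of such expressions a *replica sum*.

Sort the dummy labels according to their coincidences. Up to relabeling of the clones, $F$ becomes a finite sum $\sum_\alpha p_\alpha(n)F_\alpha$, where the $p_\alpha$ are polynomials and the $F_\alpha$ do not depend on $n$. Thus $\nu(F)$ is a polynomial in $n$. I write $\nu^0(F)$ for its value and $\nu'(F)$ for its derivative at $n=0$.

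Only polynomials are continued in this way. An identity between replica sums that holds for all large integers $n$ therefore also holds under $\nu^0$ and $\nu'$.

Suppose that the covariance of a Gaussian Hamiltonian is changed by $\lambda V(\sigma^a,\sigma^b)$, with $V(\sigma,\sigma)$ constant. Put $\mathsf V=\sum_{a<b\le n}V_{ab}$. For a function $h$ of $r$ clones, integration by parts gives [10]

$$\frac d{d\lambda}\nu(h)=\nu\Big(h\Big[\sum_{a<b\le r}V_{ab}-r\sum_{a\le r}V_{a,r+1}+\tfrac{r(r+1)}2V_{r+1,r+2}\Big]\Big)=\nu^0(h\mathsf V). \tag{15}$$

Similarly $-d\Delta/d\lambda=-\frac12\nu(V_{12})=\nu'(\mathsf V)$.

Since $\mathsf V$ is symmetric in the labels, we may apply (15) to each $F_\alpha$ and obtain $\frac d{d\lambda}\nu^0(F)=\nu^0(F\mathsf V)$. The same formula holds for $\nu'$ when all the $p_\alpha$ vanish at $0$. These formulas can be iterated.

If $V$ is bounded and $h\ge0$, (15) also shows that $\nu(h)$ changes by at most a constant factor for $0\le\lambda\le1$.

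### 3.2 The cavity expansion

I now pass from $N$ to $N+1$ at fixed $K$. Let $\varepsilon^s_a$ be the new spin of block $s$ in clone $a$. Put

$$\eta^s_{ab}=\varepsilon^s_a\varepsilon^s_b,\qquad \kappa=(1+\delta^3)^{-1/3}.$$

The symbols $\delta$ and $Q$ continue to refer to the old system. The rescaled overlap of the new system is

$$Q^+=\kappa^2(Q+\delta^2\eta).$$

The new covariance minus the old one is exactly

$$V=\kappa^3\Big(\delta\,\eta\cdot Q-\frac{\delta^2}2|Q|^2+\delta^3\Big)+\kappa^4\Big(\delta^2\eta\cdot KQ+\frac{\delta^4}2\eta\cdot K\eta\Big)-\frac{1-\kappa^4}2\,Q\cdot KQ. \tag{16}$$

Both $\delta|Q|$ and $\delta|K|$ are bounded, so $|V|\le C\delta(1+|Q|)\le C$. Interpolate linearly between the two covariances. At $\lambda=0$ the new spins are uniform and independent of everything else, and I denote the average over them by $\operatorname{Av}$.

Consider a replica sum built from terms $\delta^i a(\delta)\mu$, where $a$ is analytic and $\mu$ is a monomial in $Q,K,\eta$. Say that it has *weight* $d$ if each $\mu$ has degree at most $d+i$ in $(Q,K)$. Weights add under multiplication. The sum $\mathsf V$ has weight $0$, and all its terms have $i\ge1$.

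For $F$ of weight $d$, expand formally in $\delta$ at fixed $Q$ and $K$:

$$\operatorname{Av}(Fe^{\mathsf V})=\sum_{j\ge0}\delta^jF_j .$$

I claim that

$$\nu^0_{N+1}(F)=\sum_{j<J}\delta^j\nu^0_N(F_j)+O(\delta^Jm^{d+J}),\qquad m=1+|K|+\|Q_{12}\|_{L^{d+J}(\nu_N)}. \tag{17}$$

To see this, apply Taylor's formula in $\lambda$ to order $J$, and then expand the functions $a(\delta)$. The quantity $y=1+|K|+\max|Q_{ab}|$ is at most $C/\delta$, so every discarded term is bounded by $C\delta^Jy^{d+J}$. This includes the terms of the remainder $F\mathsf V^J$. Their averages at intermediate $\lambda$ are compared with $\nu_N$ by the last remark of Section 3.1.

For $F=1+\sum_{a<b}G_{ab}$ of weight $0$, the same argument gives

$$\Delta_N-\Delta_{N+1}+\nu'_{N+1}(F)=\sum_{j<J}\delta^j\nu'_N(F_j)+O(\delta^Jm^J). \tag{18}$$

### 3.3 Cancellation of the terms of order $1/N$

The computations of this subsection are identities between formal series, for integer $n$. Writing $e^{y\eta}=\cosh y\,(1+\eta\tanh y)$ and averaging, one finds

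$$\ln\operatorname{Av}\exp\sum_{a<b}y_{ab}\cdot\eta_{ab}=\tfrac12\sum_{a<b}|y_{ab}|^2+\mathcal T(y)+U(y)+O(y^5). \tag{19}$$

The cubic and quartic terms are

$$\mathcal T(y)=\sum_s\sum_{a<b<c}y^s_{ab}y^s_{bc}y^s_{ca},\qquad U(y)=\sum_s\Big(\sum_{\text{4-cycles}}y^s_{ab}y^s_{bc}y^s_{cd}y^s_{da}-\tfrac1{12}\sum_{a<b}(y^s_{ab})^4\Big).$$

From now on $\mathcal T$ and $U$ are evaluated at $Q$, and $\Sigma=\sum_{a<b}Q_{ab}\cdot KQ_{ab}$. By (16),

$$V=\delta\,\eta\cdot(Q+\delta KQ)-\tfrac12\delta^2|Q|^2+\delta^3\big(1-\tfrac23Q\cdot KQ\big)+O(\delta^4).$$

The terms of order $\delta^2$ cancel when this is inserted in (19), leaving

$$\operatorname{Av}e^{\mathsf V}=1+\delta^3\Big(\mathcal T+\tfrac13\Sigma+\tbinom n2\Big)+O(\delta^4). \tag{20}$$

Let $[\,\cdot\,]=\operatorname{Av}(\,\cdot\,e^{\mathsf V})/\operatorname{Av}e^{\mathsf V}$ and $\partial^s_{ab}=\partial/\partial Q^s_{ab}$. Differentiating (19) gives

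$$[\eta^s_{ab}]=\delta Q^s_{ab}+\delta^2\big((KQ_{ab})^s+\partial^s_{ab}\mathcal T\big)+O(\delta^3).$$

The average of a product of two distinct $\eta$'s is $O(\delta)$. For a polynomial $h$ we have

$$h(Q^+)=h+\delta^2\eta\cdot\nabla h-\tfrac23\delta^3Q\cdot\nabla h+O(\delta^4).$$

It follows that

$$[h(Q^+)]=h+\tfrac13\delta^3\,Q\cdot\nabla h+O(\delta^4), \tag{21}$$

$$\big[(\eta^s_{ab}-\delta Q^s_{ab})\,h(Q^+)\big]=\delta^2\Big(\partial^s_{ab}h+\big((KQ_{ab})^s+\partial^s_{ab}\mathcal T\big)h\Big)+O(\delta^3). \tag{22}$$

Equations (20) and (21) suggest that averages change by $O(1/N)$ at each step, which would not be summable. Symmetry between sites removes this term. Indeed $\eta^s_{ab}$ minus the new unscaled overlap equals $\kappa^3(\eta^s_{ab}-\delta Q^s_{ab})$. Since all sites of a block are equivalent,

$$\nu_{N+1}\big((\eta^s_{ab}-\delta Q^s_{ab})\,h(Q^+)\big)=0. \tag{23}$$

For a polynomial $P$ of degree $d$, define the replica sum of weight $d$

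$$W=P(Q^+)\Big(1-\frac\delta3\sum_{a<b}(\eta_{ab}-\delta Q_{ab})\cdot Q^+_{ab}\Big).$$

By (23), $W$ has the same $\nu_{N+1}$ average as $P(Q^+)$, for every $n$. Use (22) with $h=Q^s_{ab}P$ and sum over $s$ and $a<b$. The result is

$$\delta^2\Big(Q\cdot\nabla P+\big(2\tbinom n2+\Sigma+3\mathcal T\big)P\Big)+O(\delta^3).$$

When this is combined with (20) and (21), the terms in $\mathcal T$, $\Sigma$ and $Q\cdot\nabla P$ all cancel:

$$\operatorname{Av}(We^{\mathsf V})=P+\tfrac13\tbinom n2\delta^3P+O(\delta^4). \tag{24}$$

At $n=0$ the polynomial $\binom n2$ vanishes and has derivative $-\frac12$. Insert (24) in (17), and in (18) with $P=1$. I now write $\nu_{N+1}(P)$ for the average of $P(Q^+)$. For every $J\ge4$,

$$\nu_{N+1}(P)-\nu_N(P)=\sum_{j=4}^{J-1}\delta^j\nu_N(P_j)+O(\delta^Jm^{d+J}), \tag{25}$$

$$\Delta_{N+1}-\Delta_N=\frac1{6N}+\sum_{j=4}^{J-1}\delta^j\nu_N(G_j)+O(\delta^Jm^J). \tag{26}$$

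The $P_j$ and $G_j$ are polynomials in $K$ and in the rescaled overlaps of finitely many clones. They do not depend on $N$.

## 4 The finite size corrections

### 4.1 The critical window

Take first $x=0$. Equations (13) and (26), with $J=4$, give

$$\Delta_{N+1}-\Delta_N\le\frac1{6N}+CN^{-4/3}\big((\Delta_N+\ln N)\ln N\big)^{4/3}.$$

Suppose that $\Delta_N=O(N^a)$ with $0<a\le2/3$. Since $4(a-1)/3\le a-1-1/9$, summation gives $\Delta_N=O(\ln N+N^{a-1/10})$. Starting from (14), seven such steps give $\Delta_N=O(\ln N)$.

By (4), $\Delta_N$ is nonincreasing in $x$. Hence, uniformly in $t\in[0,1]$, (13) holds with

$$\rho_N=C(\ln N)^{2/3}. \tag{27}$$

The increments in (25) are now $O(N^{-4/3}(x+\ln N)^{d+4})$, and so they are summable. The limit $\nu_\infty(P)$ exists, and

$$|\nu_N(P)-\nu_\infty(P)|\le CN^{-1/3}(x+\ln N)^{d+4}, \tag{28}$$

with $C$ independent of $x$. For bounded $x$, all moments are therefore bounded and $m=O(1)$. This is (5) with $J=0$.

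Suppose that (5) holds at order $J$ for all polynomials. Use (25) at order $J+4$ and substitute the expansions of the $\nu_N(P_j)$. This gives

$$\nu_{N+1}(P)-\nu_N(P)=\sum_{j=4}^{J+3}a_jN^{-j/3}+O(N^{-(J+4)/3}),$$

with $a_j$ independent of $N$. Sum from $N$ to infinity. By the Euler–Maclaurin formula, $\sum_{k\ge N}k^{-j/3}$ has an asymptotic expansion in $\delta^{j-3},\delta^j,\delta^{j+3},\dots$. We obtain (5) at order $J+1$, which completes the induction.

The same summation, applied to $\Delta_N-\frac16\ln N$ and (26), proves (6).

Finally, the covariance depends on $K$ only through $\frac12Q\cdot KQ$. By (15), every derivative of $\nu_N(P)$ or $\Delta_N$ with respect to $(b,x)$ is the average of a fixed polynomial. These derivatives have locally uniform expansions as well, so the coefficients are smooth. This proves Result A.

### 4.2 The $N^{-4/3}$ term

Set $K=0$ and $P=1$, and keep one more order in Section 3.3. Equations (16) and (19) give

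$$\operatorname{Av}e^{\mathsf V}=1+\delta^3\Big(\mathcal T+\tbinom n2\Big)+\delta^4U+O(\delta^5),$$

$$\Big[\sum_{a<b}(\eta_{ab}-\delta Q_{ab})\cdot Q_{ab}^+\Big]=\delta^2\Big(3\mathcal T+2\tbinom n2\Big)+4\delta^3U+O(\delta^4).$$

The coefficient of $\delta^4$ in (24) is thus $-U/3$, and

$$\Delta_{N+1}-\Delta_N=\frac1{6N}+\tfrac13\nu'_\infty(U)N^{-4/3}+O(N^{-5/3}).$$

Summation gives $f_{(-4/3)}=-\frac12\nu'_\infty(U)$. There are two blocks, and $n(n-1)(n-2)(n-3)/8$ four-cycles in each. In terms of the overlaps of a single block,

$$f_{(-4/3)}=\tfrac34\nu_\infty(Q_{12}Q_{23}Q_{34}Q_{41})-\tfrac1{24}\nu_\infty(Q_{12}^4). \tag{29}$$

Next insert (22) and (23) in (17), divide by $\delta^2$ and let $N\to\infty$. For every polynomial $h$ of the overlaps of one block,

$$\nu^0_\infty\Big(\partial_{12}h+h\sum_{c\ne1,2}Q_{1c}Q_{2c}\Big)=0.$$

The choice $h=Q_{13}Q_{23}$ gives $\nu_\infty(Q_{12}^2Q_{13}^2)=3\nu_\infty(Q_{12}Q_{23}Q_{34}Q_{41})$. Together with (29), this proves Result B.

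The choice $h=Q_{12}$ gives $\nu_\infty(Q_{12}Q_{23}Q_{31})=\frac12$. By the Cauchy–Schwarz inequality, $e_{(-2/3)}=\frac12\nu_\infty(Q_{12}^2)$ is then strictly positive.

In particular, the Binder parameter $\frac12(3-\nu_N(Q_{12}^4)/\nu_N(Q_{12}^2)^2)$ has a complete expansion at $T_c$. Call its limit $B_c$. Jensen's inequality gives $\nu_\infty(Q_{12}^2Q_{13}^2)\ge\nu_\infty(Q_{12}^2)^2$, and so

$$f_{(-4/3)}\ge\frac{3+2B_c}6\,e_{(-2/3)}^2. \tag{30}$$

### 4.3 The Guerra–Toninelli integrand

Let $\beta=1$. The first line of (8) follows from (4) and (5). At $x=0$ the two blocks are independent and their overlaps have mean zero, so $\Psi(0)=2e_{(-2/3)}$.

For the second line, $\delta K$ is no longer small, and I do not expand in it. Equation (16) reads

$$V=\delta\,\eta\cdot\Lambda Q+\delta^2v(Q)+O(\delta^3),$$

where $v$ is a quadratic form with bounded coefficients that does not involve $\eta$. Put

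$$S=\frac{Q^1+Q^2}{\sqrt2},\qquad \zeta=\frac{\eta^1-\eta^2}{\sqrt2},\qquad G=(\zeta_{12}-\delta D_{12})(D_{12}+\delta^2\zeta_{12}).$$

By (23), $\nu_{N+1}(G)=0$. The two components of $\Lambda Q$ are $(S\pm(1-t)D)/\sqrt2$. Up to terms of order $\delta^3$,

$$\operatorname{Av}G=-\delta D_{12}^2+\delta^2,\qquad \operatorname{Av}(G\mathsf V)=\delta(1-t)D_{12}^2,$$

$$\tfrac12\operatorname{Av}(G\mathsf V^2)=\delta^2\,\frac{1-t}{\sqrt2}\,D_{12}\sum_{c\ne1,2}(S_{1c}D_{2c}+D_{1c}S_{2c}).$$

The neglected terms and the third-order Taylor remainder have averages $O(\delta^3\rho_N^4)$. Using (27) and $t=x\delta$, we obtain

$$x\,\nu_N(D_{12}^2)=1-2\sqrt2\,(1-t)\,\nu_N(D_{12}D_{13}S_{23})+O(\delta\ln^3N).$$

By (13) and (27), the cubic average is at most $\rho_N\nu_N(D_{12}^2)+O(\delta)$ in absolute value. For $x\ge\ln^3N$ this first gives $\nu_N(D_{12}^2)\le C/x$. Since $\delta\le1/x$, it then gives

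$$\nu_N(D_{12}^2)=\frac1x+O\Big(\frac{\ln^3N}{x^2}\Big),\qquad \ln^3N\le x\le N^{1/3}. \tag{31}$$

This is the second line of (8).

For the tail of $\Psi$, take $x$ large and $N=\lceil x^{24}\rceil$. Equation (28) gives $|\nu_N(D_{12}^2)-\Psi(x)|\le Cx^{-2}$. With (31), this yields $\Psi(x)=1/x+O(x^{-2}\ln^3x)$.

For the sum rule, integrate (4) from $t=0$ to $t=1$. Both ends are SK models, to which (6) applies, so

$$2\Big(\frac{\ln N}{12}+f_{(-1)}\Big)-\Big(\frac{\ln 2N}{12}+f_{(-1)}\Big)=\frac14\int_0^{N^{1/3}}\nu_N(D_{12}^2)\,dx+o(1).$$

Split the integral at $N^{1/30}$. Below this point, (28) replaces the integrand by $\Psi$ with total error $O(N^{-1/10})$. Above it, (31) replaces the integrand by $1/x$ with total error $o(1)$. The integral is therefore

$$\tfrac13\ln N+\int_0^\infty\Big(\Psi(x)-\frac1{1+x}\Big)dx+o(1).$$

The logarithms cancel and (9) follows. This completes the proof of Result C.

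### 4.4 Binary couplings

The simulations of [1] use couplings $\pm1$. The argument below covers every bounded symmetric law. I work with one block at $x=0$.

For a nonempty finite set $I$ of clones, let $q_I=N^{-1}\sum_i\prod_{a\in I}\sigma_i^a$. I first show that, in the Gaussian model, $\nu_N(q_{I_1}\cdots q_{I_r}P)$ has a complete expansion in $\delta$ and is $O(\delta^r)$.

The proof is by induction on $r$, the case $r=0$ being (5). At size $N+1$, site symmetry replaces the first factor by $\varepsilon_{I_1}=\prod_{a\in I_1}\varepsilon_a$. The other factors equal $\kappa^3(q_I+\delta^3\varepsilon_I)$. Since $|q_I|\le1$, the expansion (17) still applies, and its terms contain fewer than $r$ factors $q_I$. A term with $r-1$ such factors carries at least one power of $\delta$, because $\operatorname{Av}\varepsilon_{I_1}=0$. Each further missing factor brings $\delta^3$. This completes the induction.

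Now let $J_{ij}$ have cumulants $k_p$, and use the couplings $\sqrt\lambda J_{ij}+\sqrt{1-\lambda}\,g_{ij}$, with $g_{ij}$ standard Gaussian. The $p$th derivative of $\langle h\rangle$ with respect to one coupling is $O(N^{-p/2}\|h\|_\infty)$. As in Section 3.1, it is obtained by inserting $(\beta N^{-1/2}\sum_a\sigma^a_i\sigma^a_j)^p$ and setting $n=0$.

The cumulant expansion states that

$$\mathbb E\,J\varphi(J)=\sum_{p\le p_0}\frac{k_p}{(p-1)!}\,\mathbb E\varphi^{(p-1)}(J)+O\big(\|\varphi^{(p_0)}\|_\infty\big).$$

Apply it to each coupling. The terms $p=2$ cancel against the Gaussian part, and the odd cumulants vanish. Thus

$$\frac d{d\lambda}\nu(h)=\nu^0(h\mathsf X)+O\big(N^{2-p_0/2}\|h\|_\infty\big),\qquad \frac d{d\lambda}\overline{\ln Z}=\nu'(\mathsf X)+O\big(N^{2-p_0/2}\big), \tag{32}$$

where

$$\mathsf X=\sum_{\substack{4\le p\le p_0\\ p\text{ even}}}\frac{k_p\beta^p\lambda^{p/2-1}}{4(p-1)!}\,N^{2-p/2}\sum_{a_1,\dots,a_p}\Big(q_I^2-\frac1N\Big).$$

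Here $I$ is the set of labels that occur an odd number of times among $a_1,\dots,a_p$, and $q_\emptyset=1$.

The spin-independent part of $\mathsf X$ is a polynomial in $n$ that vanishes at $0$, so it does not contribute to $\nu^0$. The rest is a combination, with bounded coefficients, of squares $q_I^2$ with $I\ne\emptyset$.

For $h\ge0$, Gronwall's lemma bounds $\nu(h)$ by a constant times its Gaussian value, plus the error in (32). Iterate the integrated form of (32) $J$ times, with $p_0$ large enough. By the Gaussian estimate just proved, the remainder is $O(\delta^{2J})$, and all the other terms have complete expansions. This proves (5) and (6) for the new couplings.

For $p=4$ there are $3n^2-2n$ choices of labels with $I=\emptyset$. The second equation in (32) therefore shows that $\overline{\ln Z}$ changes by $-k_4\beta^4/24+O(N^{-2/3})$. This proves Result D. For couplings $\pm1$, $k_4=-2$ and $f_{(-1)}$ is lowered by exactly $1/12$.

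### 4.5 Conclusions

In the critical window, the free energy of the SK model contains a single logarithm, followed by a complete asymptotic series in $N^{-1/3}$. The internal energy and all overlap moments have such series with no logarithm.

The Guerra–Toninelli integrand has the scaling form proposed in [1]. Its tail is $-1/(2Nt)$, where $2N$ is the total number of spins. The integral of this tail produces the coefficient $1/12$, and the finite part of the integral determines $f_{(-1)}$.

The coefficients are identified through limiting overlap moments, and I have not evaluated them numerically. Inequality (30) shows that $f_{(-4/3)}$ is positive whenever $B_c>-3/2$, a condition that I have not proved. The exponent at fixed $T<T_c$ lies outside the reach of this expansion.
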